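\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}

\title{Nonexistence of twists generating all exotic K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yasui asked whether all smooth structures on a compact 4-manifold can be produced by removing one codimension zero submanifold $W$ and regluing it in all possible ways. He obtained negative answers when $b_1(\partial W)$ is bounded in advance. Here we show that the answer is negative for the K3 surface, with no hypothesis on $W$ or on the gluing maps. In fact, twisting finitely many submanifolds of finitely many 4-manifolds always misses infinitely many symplectic homotopy K3 surfaces. The proof combines a finiteness property of Seiberg-Witten series under twists with a genus bound for surfaces whose orthogonal lattice is $E_8\oplus E_8$.
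\end{abstract}

\maketitle

\section{Introduction}
A central goal of 4-dimensional topology is to find a construction that yields every smooth structure on a given 4-manifold. Many known constructions are twists: one cuts out a compact codimension zero submanifold and glues it back by another map. By the cork theorem (\cite{CFHS}, \cite{Ma}), a single twist relates any two smooth structures on a simply connected closed 4-manifold. Melvin and Schwartz \cite{MS} showed that one contractible submanifold serves for any finite family, and Gompf \cite{G} found contractible submanifolds that generate infinite families.

In the other direction, Tange \cite{T} found infinite families that the powers of a cork twist cannot generate, and Yasui \cite{Y} extended this to submanifolds whose boundary has small first Betti number. In this paper we treat arbitrary submanifolds. As in Tange's theorem, the embedding is fixed. For results in which it varies, see \cite{Y} and \cite{L}.

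\subsection{Nonexistence of twists generating all smooth structures on the K3 surface}
Our terminology follows \cite{Y}.

\begin{definition}
A \textit{$4$-manifold pair} $(X,W)$ consists of a smooth oriented 4-manifold $X$ and a compact, possibly disconnected, codimension zero submanifold $W$. An oriented 4-manifold is \textit{obtained from $X$ by twisting $W$} if it is diffeomorphic to $(X-\operatorname{int}W)\cup_fW$ for a self-diffeomorphism $f$ of $\partial W$. We allow $f$ to permute components and to reverse orientations.
\end{definition}

\begin{problem}[{\cite[Problem 1.2]{Y}}]\label{prob}
Given a compact oriented smooth 4-manifold $X$, is there a submanifold $W$ such that every smooth structure on $X$ is obtained by twisting $W$?
\end{problem}

For each $n$, Yasui found simply connected closed 4-manifolds for which no $W$ with $b_1(\partial W)<n$ works. His obstruction is the growth of minimal genera. It gives no control over the classes that cross $\partial W$, and so his manifolds have to grow with $n$. We remove the bound altogether.

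\begin{theorem}\label{thm:main}
Let $(X_1,W_1),\dots,(X_l,W_l)$ be $4$-manifold pairs with each $X_i$ closed. Then there exist infinitely many pairwise non-diffeomorphic symplectic 4-manifolds homeomorphic to the K3 surface, none of which is obtained from any $X_i$ by twisting $W_i$.
\end{theorem}

\begin{corollary}
No compact codimension zero submanifold of the K3 surface generates all of its smooth structures by twisting. Thus Problem~\ref{prob} has a negative answer even for simply connected closed 4-manifolds.
\end{corollary}

The manifolds in the theorem are easy to describe.

\begin{example}
Write the K3 surface as the fiber sum of two copies of $E(1)$, with neck $T^3\times[0,1]$. Take many linear 2-tori in $T^3$, pointing in different directions, and place them at different levels of the neck. Knot surgery along these tori, using fibered knots with generic Alexander polynomials of high degree, gives the required manifolds.
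\end{example}

The proof has three parts. First we show that, as far as Seiberg-Witten invariants can tell, a twist along $W$ is a regluing of a bounded number of circle bundles, which we call \textit{blocks}. The Seiberg-Witten series is then a bounded sum of products with one factor for each block. Next we show that a block in one of our examples carries at most two of the three variables of the series. Finally we count parameters, as in Hilbert's remark on his thirteenth problem: a generic function of three variables cannot be assembled from a bounded number of functions of two variables.

\subsection{Nonexistence of genus three surfaces orthogonal to $E_8\oplus E_8$}
The second part rests on the following genus bound.

\begin{theorem}\label{thm:genus}
Let $Z$ be a closed connected oriented smooth 4-manifold with $b_1=0$ and $b_2^+=1$. Let $\Sigma\subset Z$ be a connected oriented surface of square zero with $H_1(Z,\Sigma;\Z)=0$. Suppose that, modulo torsion, $[\Sigma]$ is a positive multiple of a primitive class $F$ with $F^\perp/F\cong-(E_8\oplus E_8)$. Then $\Sigma$ has genus at least four.
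\end{theorem}

Genus bounds in terms of the orthogonal lattice go back to Fr{\o}yshov \cite{Fr} and were developed by Scaduto (\cite{S1}, \cite{S2}) using instantons. The other even unimodular definite lattice of rank 16 does occur in genus three, for the hyperelliptic fibration on $\mathbb{CP}^2\#17\overline{\mathbb{CP}}{}^2$. A proof must therefore distinguish the two lattices.

We do this by a quadratic relation among Seiberg-Witten invariants (Proposition~\ref{prop:quad}), which we derive from $U(2)$ monopoles with two spinors. The method is the cobordism argument of Pidstrigach and Tyurin \cite{PT} and of Feehan and Leness \cite{FL}, combined with a large perturbation in the manner of Taubes \cite{Ta}. The idea of placing all basic classes in the top level, so that no gluing of instantons is needed, comes from \cite{FKLM}. For $b_2^+>1$ the relation is closely related to the simple type theorem recently proved by He, Li and Wang \cite{HLW}. We do not use their theorem, and we claim no priority for relations of this kind. We give a full proof, since we need the case where $b_2^+=1$ and the homology has torsion.

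\section{Blocks and cylinder rank}\label{sec:def}
In this section, we fix our conventions and introduce the two notions used to state the finiteness result.

Manifolds are smooth, and 3- and 4-manifolds are oriented unless they occur as bases of bundles. On a closed 4-manifold we identify $H_2$ with $H^2$, and \textit{classes} are taken modulo torsion. For a characteristic class $K$ we put $d(K)=(K^2-2\chi-3\sigma)/4$. If $b_2^+(X)>1$, the \textit{Seiberg-Witten series} of $X$ is the finite sum
\[
\SW_X(h)=\sum_{d(c_1(\fs))=0}SW_X(\fs)\,e^{c_1(\fs)\cdot h},\qquad h\in H_2(X;\R).
\]
Its overall sign will not matter.

\begin{definition}
A \textit{block} is a 4-manifold $N=P\times[0,1]$, where $P$ is the oriented total space of a circle bundle over a compact connected surface $B$ with non-empty boundary. The surface $B$ may be non-orientable. For a block $N$ in a 4-manifold $X$, let $J(N)$ be the image of $H_2(N;\R)$ in $H_2(X;\R)$.
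\end{definition}

A block has connected boundary and a 2-dimensional spine. It retracts onto a part of its boundary, so $J(N)$ is isotropic. It is a circle bundle over $B\times[0,1]$, and the preimage of an embedded orientation preserving loop is a torus of square zero, which we call \textit{vertical}. The class of this torus defines a homomorphism from the orientation preserving subgroup of $\pi_1(B)$ to $H_2(N;\R)$. By transfer from the orientation cover, its image spans $H_2(N;\R)$.

\begin{definition}
A function of variables $n_1,\dots,n_m$ has \textit{cylinder rank} at most $R$ if it is a sum of $R$ products $f_1f_2\cdots f_m$, where each $f_j$ is independent of $n_j$.
\end{definition}

This is a linear version of the cylinder intersections of communication complexity \cite{BNS}.

\section{Cylinder ranks and twists}\label{sec:twist}
In this section, we show that twisting a fixed submanifold keeps cylinder ranks bounded.

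\begin{theorem}\label{thm:finite}
For each $4$-manifold pair $(X,W)$ with $X$ closed, there exist integers $m\ge2$ and $R$ with the following property. Suppose that $X'$ is obtained from $X$ by twisting $W$, is simply connected, and satisfies $b_2^+>1$ and $\SW_{X'}\ne0$. Then $X'$ contains blocks $N_1,\dots,N_m$ satisfying the following condition.
\begin{itemize}
\item[$(*)$] If $k_j\in H_2(X';\R)$ is orthogonal to $J(N_j)$ for each $j$, then for almost every $h\in H_2(X';\R)$ the function $n\mapsto\SW_{X'}(h+\sum_jn_jk_j)$ on $\Z^m$ has cylinder rank at most $R$.
\end{itemize}
\end{theorem}

We first prove the case where $W$ is itself a union of blocks, which contains the main idea.

\begin{proposition}\label{prop:blocks}
Let $N_1,\dots,N_m$ $(m\geq2)$ be disjoint blocks in a closed connected 4-manifold. Then there exists $R$ such that $(*)$ holds for every $X'$ with $b_2^+>1$ obtained by regluing each $N_j$ by an orientation preserving diffeomorphism of $\partial N_j$.
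\end{proposition}

\begin{proof}
We use monopole Floer homology with real local coefficients \cite[Sections 3.7--3.10]{KM}. Let $Y$ be a closed connected 3-manifold with a real 1-cycle $\eta$. A 4-manifold $Q$ bounded by $Y$ and a 2-chain $\nu$ bounded by $\eta$ determine a class $\psi(Q,\nu)\in\widehat{HM}_\bullet(Y;\Gamma_\eta)$. Suppose that $(Q',\nu')$ completes $(Q,\nu)$ to a closed 4-manifold with $b_2^+>1$ and a 2-cycle. Then the value of the Seiberg-Witten series on this cycle is obtained by applying to $\psi(Q,\nu)$ a linear functional determined by $(Q',\nu')$. This holds if $[\eta]\ne0$ \cite[Section 3.9]{KM}, and also if $b_2^+(Q')>1$ \cite[Section 27]{KM}.

We first make two finite lists of fillings of $Y=\partial N_j$.

(a) Fix integral cycles $\eta_1,\dots,\eta_b$ forming a basis of $H_1(Y;\R)$, and put $\eta(t)=\sum t_a\eta_a$. A \textit{good filling} is a filling $Q$ with $b_2^+(Q)>1$, together with chains $\nu(t)=\zeta+\sum t_a\nu_a$, where $\zeta$ is a real cycle, $\partial\nu_a=\eta_a$, and $2\nu_a$ is integral. We claim that there are finitely many good fillings whose classes $\psi(Q,\nu(t))$ span those of all good fillings, for every $t\ne0$.

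Indeed, for $t\ne0$ the group $\overline{HM}_\bullet(Y;\Gamma_{\eta(t)})$ vanishes \cite[Section 3.9]{KM}, so the other two Floer groups are isomorphic. In each torsion spin$^c$ structure, one of their complexes is bounded above and the other is bounded below. The non-torsion spin$^c$ structures have finitely many generators in all. Hence $\psi(Q,\nu(t))$ is determined linearly by the coefficients of its defining chain at a finite set of critical points, and this set is independent of $t$ and $Q$. The coefficient at a critical point $\mathfrak a$ is a finite sum of terms $\pm\exp(\frac{i}{2\pi}\int_{\nu(t)}F_{A^t})$. Modulo $\frac12\Z$, the number $\frac{i}{2\pi}\int_{\nu_a}F_{A^t}$ is determined by the holonomy of $\mathfrak a$ along $\eta_a$. So, up to a factor depending only on $\mathfrak a$ and $t$, the coefficient is a real Laurent polynomial in the $e^{t_a/2}$. The vectors of coefficients of all good fillings thus generate a submodule of a finitely generated module over a Noetherian ring. Finitely many of them generate it, which proves the claim.

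(b) The classes $\psi(N_j,0)$, for all identifications of $\partial N_j$ with $Y$, span a finite dimensional space. Indeed, a spin$^c$ structure on $N_j$ is determined by its restriction to the boundary, so $\psi(N_j,0)$ is a finite sum of homogeneous classes. Diffeomorphisms preserve the rational gradings of the torsion summands, and the non-torsion part is finite dimensional. We choose finitely many identifications whose classes span.

Now let $X'$, $h$ and $k_1,\dots,k_m$ be given. Represent these classes by cycles that meet each $\partial N_j$ in a cycle of the form $\eta(t)$. We may assume that $k_j$ misses $N_j$, and that all the cycles miss $N_j$ when $J(N_j)=0$. Then the part of $h_n=h+\sum n_jk_j$ lying in $N_j$ is independent of $n_j$.

Suppose $J(N_j)\ne0$. Choose disjoint vertical tori, each non-zero in $H_2(X';\R)$, whose loops generate the orientation preserving subgroup of $\pi_1(B)$. This is possible because we can multiply any generator by a fixed loop whose torus is non-zero. For almost every $h$ we have $h_n\cdot T\ne0$ for all $n$ and all these tori $T$. Form the fiber sum with $E(2)$ along each $T$, and replace the normal disks in $h_n$ by punctured sections. For $[\eta]\ne0$ the Floer group of $T^3$ is one dimensional \cite[Section 3.10]{KM}. The classes of $T^2\times D^2$ and of the fiber complement in $E(2)$ are both non-zero, because $\SW_{E(2)}=1$. So each fiber sum multiplies the value of the series by a non-zero number depending only on $h_n\cdot T$, and this number is independent of $n_j$.

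The block has now become a filling with $b_2^+>1$ whose first homology has order at most two. Hence the part of $h_n$ in it is a chain $\nu(t)$ of a good filling. Here $t\ne0$, since $T$ is homologous to a cycle in $\partial N_j$.

We expand the classes of these fillings one after another, using the lists (a). We then expand the blocks with $J(N_j)=0$, using the lists (b). The complement of such a block has $b_2^+>1$ at every stage: either it contains a good filling, or all $J(N_i)$ vanish and the exterior of the blocks carries $H_2(X';\R)$. We obtain
\[
\SW_{X'}(h_n)=\sum_i f_{i,1}(n)\cdots f_{i,m}(n)\,\SW_{M_i}(h_{i,n}).
\]
Here $f_{i,j}$ is independent of $n_j$, the class $h_{i,n}$ is an affine function of $n$, and $i$ runs over choices of fillings from the lists. The closed manifolds $M_i$ therefore belong to a finite collection independent of $X'$. So the functions $\SW_{M_i}(h_{i,n})$ involve a bounded number of exponentials of affine functions. Each exponential has cylinder rank one, since $m\ge2$.
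\end{proof}

To pass to a general $W$, we collect known facts about 3-manifolds.

\begin{lemma}\label{lem:mcg}
Let $Y$ be a closed connected 3-manifold.

$(1)$ There are disjoint spheres in $Y$ such that surgery on them gives a 3-manifold with irreducible components, and every orientation preserving diffeomorphism of $Y$ extends over the trace of the surgery.

$(2)$ Suppose that $Y$ is irreducible. Then there are circle bundles $P_1,\dots,P_m\subset Y$ over connected surfaces with boundary, not necessarily disjoint or distinct, such that every mapping class is a product $f_0g_1\cdots g_m$. Here $f_0$ belongs to a fixed finite set, and $g_j$ is supported in $\operatorname{int}P_j$.
\end{lemma}

\begin{proof}
(1) Take a minimal system of spheres that splits off the irreducible summands $Y_i$ and removes the summands $S^1\times S^2$. Upside down, the trace consists of a 4-ball joined by 1-handles to the products $Y_i\times[0,1]$, with one further 1-handle for each $S^1\times S^2$. (If there is no $Y_i$, the 4-ball is punctured.) The mapping class group of $Y$ is generated by diffeomorphisms of summands, interchanges, spins and slides \cite{Mc}. The first three kinds visibly extend, and a slide extends by dragging the foot of a 1-handle.

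(2) The mapping class group is finite if $Y$ is not Haken, is a Sol manifold, or is flat with $b_1=0$ (see \cite{HM}). For $T^3$ the orientation preserving group is $SL_3(\Z)$. Each of its elements is a product of a bounded number of elementary matrices \cite{CK}, and each elementary matrix is supported near a coordinate torus.

In the other cases, twists along incompressible tori generate a subgroup of finite index \cite[Corollary 27.6]{J}. If $Y$ is not flat, every such torus is isotopic to a vertical torus in the characteristic submanifold. We take the $P_j$ to be its components, with neighborhoods of the singular fibers and of one regular fiber removed. They are disjoint, so the factors can be collected. If $Y$ is flat with $b_1=1$, we use the Seifert fibration over a sphere. The only further torus is the fiber of the unique fibration over $S^1$. Its twists form a normal subgroup, so it suffices to add its neighborhood to the list.
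\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The diffeomorphisms of $Y=\partial W$ preserving each component and its orientation form a subgroup of finite index. After replacing $X$ by one of finitely many oriented manifolds, we may thus assume that $X'$ is obtained by regluing $X$ along $Y$ by such a map $f$.

Perform surgery on the spheres of Lemma~\ref{lem:mcg}(1), regarded as spheres of square zero in $X$ and in $X'$. Call the results $\widehat X$ and $\widehat X'$. This replaces a collar of $Y$ by the double of the trace. Since $f$ extends over the trace, $\widehat X'$ is obtained by regluing $\widehat X$ along a fixed 3-manifold with irreducible components. Regluing by a product of maps is the same as regluing by its factors along parallel copies. Moreover, regluing $P_j\times[0,1]$ along its middle level by $g_j$ gives $P_j\times[0,1]$ again. By Lemma~\ref{lem:mcg}(2), $\widehat X'$ is therefore obtained from one of finitely many 4-manifolds by regluing fixed disjoint blocks $N_1,\dots,N_m$. Adding blocks that are reglued by the identity, we may assume that $m\ge2$ is the same in all cases.

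Since $\SW_{X'}\ne0$, the spheres are null-homologous in $X'$. Hence $X'$ is recovered from $\widehat X'$ by surgery on circles forming a basis of $H_1(\widehat X';\Q)$. These circles can be moved off the blocks, so the blocks lie in $X'$.

The circles may depend on $f$, and we now replace them by fixed ones. Choose once and for all finitely many disjoint framed circles generating the first homology of the exterior of the blocks. They also generate $H_1(\widehat X')$, so some of them form a rational basis. Let $X''$ be the result of surgery on that basis.

Surgery on any rational basis $\gamma_1,\dots,\gamma_b$ of $H_1(\widehat X')$ preserves $H_2(\,\cdot\,;\R)$. By the surgery formula (\cite[Section 2]{OS}, \cite{KLS}), the series of the result is a non-zero multiple of
\[
\sum_{\fs}SW_{\widehat X'}(\fs)(\gamma_1\wedge\dots\wedge\gamma_b)\,e^{c_1(\fs)\cdot h}.
\]
Thus $\SW_{X'}$ and $\SW_{X''}$ are proportional, under an isometry that matches the subspaces $J(N_j)$. The manifold $X''$ belongs to one of finitely many families of the kind treated in Proposition~\ref{prop:blocks}, and the theorem follows.
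\end{proof}

\section{Estimating the homology of blocks}\label{sec:estimate}
In this section, we prove Theorem~\ref{thm:genus} and the following consequence.

\begin{theorem}\label{thm:planar}
Let $X$ be a homotopy K3 surface. Suppose that its basic classes span $I\otimes\R$, where $I\subset H_2(X;\Z)$ is a primitive isotropic sublattice of rank three with $I^\perp/I\cong-(E_8\oplus E_8)$. Then $J(N)$ is a proper subspace of $I\otimes\R$ for every block $N\subset X$.
\end{theorem}

\begin{proof}[Proof assuming Theorem~\ref{thm:genus}]
By the adjunction inequality, vertical tori are orthogonal to $I$. Since $I^\perp/I$ is definite, they lie in $I$. Suppose that three of them are independent. A regular neighborhood of the wedge of their loops is an orientable handlebody $H$ of genus three, and the circle bundle over it is trivial. We obtain $S^1\times H\subset X$. Let $V$ be its exterior.

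In the exact sequence
\[
H_2(V)\to H_2(X)\to H^2(S^1\times H)\to H_1(V)\to0
\]
the middle map has rank three and kernel $I^\perp$. So $b_1(V)=0$, and $H_2(V)$ maps onto $I^\perp$. Put $\Sigma=\partial H$ and $Z=V\cup(D^2\times\Sigma)$. Then $b_1(Z)=0$, $\chi(Z)=20$ and $\sigma(Z)=-16$, so $b_2^+(Z)=1$. The class of $\Sigma$ is not torsion, since its meridian is torsion in $V$. Also $H_1(Z,\Sigma)\cong H_1(X,S^1\times H)=0$. Finally, $F^\perp/F$ has rank 16 and contains the unimodular lattice $I^\perp/I$, so the two are equal. This contradicts Theorem~\ref{thm:genus}.
\end{proof}

To state the quadratic relation, let $Z$ be a closed connected 4-manifold with $b_1=0$ and $b_2^+$ odd. We now use the Seiberg-Witten invariants of all dimensions $d\geq0$. If $b_2^+=1$, we choose a forward component of the positive cone. We work in the chamber that contains the unperturbed equations whenever $c_1(\fs)\cdot\omega<0$, where $\omega$ is the forward self-dual harmonic form.

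We call a class $K$ \textit{basic} if $SW_Z(\fs)\ne0$ for some $\fs$ with $c_1(\fs)=K$ modulo torsion. Let $S(K)$ be the sum of $SW_Z(\fs)$ over all such $\fs$. A basic class may have $S(K)=0$. For $b_2^+=1$ we will use two standard facts.
\begin{itemize}
\item[(F1)] Each half-space $K\cdot\omega\le\text{const}$ contains only finitely many basic classes.
\item[(F2)] If $K$ is characteristic and $d(K)\ge0$, then $S(K)$ and $S(-K)$ are not both zero.
\end{itemize}
The first follows from the a priori bounds, and the second from wall crossing and conjugation. In particular, for any $b_2^+$, only finitely many pairs of basic classes have a given sum.

Fix a class $\theta$. For characteristic classes $K_1,K_2$ put $L=(K_1-K_2)/2$, $d_i=d(K_i)$ and
\[
p(K_1,K_2)=d_1+d_2-L^2-L\cdot\theta.
\]
Let $\gamma(K_1,K_2)$ be the coefficient of $u^{d_1/2}v^{d_2/2}$ in $(1+u+v)^{-a_0}(1+u)^{-a_1}(1+v)^{-a_2}$, where
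\begin{equation}\label{eq:ind}
a_0=-(L+\theta)^2-\frac{\chi+\sigma}2,\quad
a_1=\frac{(K_1+2\theta)^2-\sigma}8,\quad
a_2=\frac{(K_2-2\theta)^2-\sigma}8.
\end{equation}
Note that $\gamma=1$ when $d_1=d_2=0$.

\begin{proposition}\label{prop:quad}
Let $c$ be a class and $p_0$ a positive integer. Suppose that $p(K_1,K_2)\ge p_0$ for all ordered pairs of basic classes with sum $c$. Then
\[
\sum\pm\gamma(K_1,K_2)\,S(K_1)\,S(K_2)=0
\]
for some choice of signs, where the sum runs over those pairs with $p(K_1,K_2)=p_0$.
\end{proposition}

We prove this proposition in Section~\ref{sec:quad}.

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Suppose that $\Sigma$ has genus at most three. Adding handles, we may assume that the genus is three. Take $F$ to be forward, and put $\ell(K)=K\cdot F/2$. We have $d(K)=(K^2+8)/4$, which is even.

The higher type adjunction inequality \cite[Section 1]{OS} states that a basic class with $K\cdot\Sigma<0$ satisfies $|K\cdot\Sigma|+2d(K)\le2g(\Sigma)-2$. It holds whenever $b_1=0$, both for $b_2^+>1$ and in our chamber for $b_2^+=1$. Since $F^\perp$ is negative semi-definite, a basic class $K$ therefore has the following properties.
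\begin{itemize}
\item If $\ell(K)<0$, then $\ell(K)\in\{-1,-2\}$ and $K^2=-8$.
\item If $\ell(K)=0$, then $d(K)\le2$, with equality exactly when $K\in\Z F$.
\end{itemize}

\textit{Step 1. The class $F$ is characteristic, and there is a class $K_0$ with $\ell(K_0)=-2$ and $S(K_0)\ne0$.}

Since $F^\perp$ is even, either $0$ or $F$ is characteristic. By (F1) and (F2), there is a least integer $n$ with $S(nF)\ne0$, and $n\le1$. Take $c=2nF$ and $\theta=0$. A pair with sum $c$ has $p=8-d_1-d_2$.

Consider a basic pair with sum $c$. If $\ell(K_1)=\ell(K_2)=0$, then $p\ge4$, with equality only for multiples of $F$. Among these, only $(nF,nF)$ has $S(K_1)S(K_2)\neq0$. If $\ell(K_2)<0$, then $d_2=0$ and $d_1=-2n\ell(K_2)$. So again $p\ge4$, with equality only if $n=1$ and $\ell(K_2)=-2$. The case $\ell(K_1)<0$ is symmetric.

Thus Proposition~\ref{prop:quad} applies with $p_0=4$. The number $\gamma(nF,nF)$ is the coefficient of $uv$ in $(1+u+v)^2(1+u)^{-2}(1+v)^{-2}$, which is $-2$. Hence some other term is non-zero. This gives $n=1$ and the class $K_0$. The adjunction inequality for $K_0$ also gives $[\Sigma]=F$.

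\textit{Step 2. The class $K_0$ is the only basic class with $\ell=-2$.}

We pass to a manifold without torsion. Let $Z'$ be $S^2\times S^2$ blown up at the 16 base points of a pencil of curves of bidegree $(2,4)$. The fiber has genus three, is characteristic, and has simply connected complement. Let $M$ be the fiber sum of $Z$ and $Z'$ along $\Sigma$ and this fiber. Then $H_1(M)=H_1(Z,\Sigma)=0$, $b_2^+(M)=7$ and $b_2^-(M)=39$.

Both sides of the neck have $b_1=0$. So $\Sigma$ and the six rim tori span an isotropic subspace of dimension seven. Its orthogonal lattice $G$ is negative semi-definite, and has rank 32 modulo its radical. This quotient contains an even unimodular lattice of rank 16 from each side, so $G$ is even.

Let $\mathcal B$ be the set of basic classes of $M$ with $K\cdot\Sigma=-4$. By the adjunction inequalities, its convex hull is a face of the convex hull of all basic classes, its members have $d=0$, and their differences lie in $G$. Let $K_1,K_2$ be adjacent vertices of this face, and suppose that $L^2<0$. The line through them then contains no other class with $d=0$. So the only basic pairs with sum $K_1+K_2$ are $(K_1,K_2)$ and $(K_2,K_1)$.

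Write $L=jL_0$ with $L_0$ primitive and $j>0$, and choose $\theta$ with $\theta\cdot L_0=1$. The two values of $p$ are $-L^2-j$ and $-L^2+j$, and $-L^2-j\ge2j^2-j>0$. Proposition~\ref{prop:quad} gives $S(K_1)S(K_2)=0$. This is impossible, as $H^2(M)$ is torsion free. Hence all edges, and so all differences of members of $\mathcal B$, lie in the radical of $G$.

The anticanonical class of $Z'$ has invariant $\pm1$ and evaluates to $-4$ on the fiber. Let $\fs$ be a spin$^c$ structure on $Z$ with $c_1(\fs)\cdot\Sigma=-4$ and $d=0$. By the product formula \cite{MST}, $\pm SW_Z(\fs)$ is a sum of invariants of spin$^c$ structures on $M$ that agree with $\fs$ on $Z-\Sigma$. So any basic class of $Z$ with $\ell=-2$ agrees with a member of $\mathcal B$ on $H_2(Z-\Sigma)$. Two such classes therefore agree on $F^\perp$, and differ by a multiple of $F$. Since their squares are equal, they coincide.

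\textit{Step 3. There is a characteristic class $K$ such that}
\begin{equation}\label{eq:K}
K^2=-8,\qquad\ell(K)=-1,\qquad K\cdot K_0=-2.
\end{equation}

Since $F$ is characteristic, the lattice of $Z$ splits as $\langle F,e\rangle\oplus-(E_8\oplus E_8)$, with $e\cdot F=1$ and $e^2=-1$. Write $K_0=F-2y$. Then $y\cdot F=2$ and $y^2=0$, so $y=2e+(1+|w|^2/4)F+w$ for some $w\in E_8\oplus E_8$ with $|w|^2\in4\Z$. For $v\in E_8\oplus E_8$ put
\[
K=F-2\bigl(e+\tfrac12|v|^2F+v\bigr).
\]
Then $K^2=-8$, $\ell(K)=-1$ and $K\cdot K_0=|2v-w|^2-10$. So we need a vector of norm 8 congruent to $w$ modulo 2.

Every class in $E_8/2E_8$ has minimal norm $0$, $2$ or $4$. Adding twice a suitable root to a minimal vector gives a vector of norm $8$, $6$ or $8$, respectively. Up to order, the minimal norms of the two components of $w$ are $(0,0)$, $(4,0)$, $(2,2)$ or $(4,4)$. These classes contain vectors with norms $(8,0)$, $(8,0)$, $(6,2)$ and $(4,4)$, as required. This is the only step that distinguishes $E_8\oplus E_8$ from the other even lattice of rank 16.

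\textit{Step 4. If $K$ satisfies \eqref{eq:K}, then $S(K)=S(-K)=0$.}

Take $\theta=F$. By Step 2, the only possible basic pairs with sum $K+K_0$ are $(K,K_0)$ and $(K_0,K)$. They have $p=2$ and $p=4$. Proposition~\ref{prop:quad} gives $S(K)S(K_0)=0$, so $S(K)=0$.

A pair with sum $K_0-K$ has $p=5-d_1-d_2-\ell(K_1)+\ell(K_2)$. For a basic pair, $(\ell(K_1),\ell(K_2))$ takes one of four values.
\begin{itemize}
\item For $(1,-2)$, the pair is $(-K,K_0)$, and $p=2$.
\item For $(-2,1)$, the pair is $(K_0,-K)$, and $p=8$.
\item For $(-1,0)$, we have $p\ge4$.
\item For $(0,-1)$, we have $p\ge2$, with equality only if $K_1\in\Z F$. In that case $K_2^2=-8$ forces $K_2=K_0-K-F$. This class satisfies \eqref{eq:K}, so $S(K_2)=0$.
\end{itemize}
Proposition~\ref{prop:quad} gives $S(-K)S(K_0)=0$, so $S(-K)=0$.

Steps 3 and 4 contradict (F2).
\end{proof}

\section{Monopoles with two spinors}\label{sec:quad}
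In this section, we prove Proposition~\ref{prop:quad} by localizing a circle action on a moduli space. The moduli space has two sources of non-compactness: large spinors and bubbling. We exclude the first by a large perturbation, and the second by making all lower Uhlenbeck levels empty.

\subsection{The equations}
We may assume that the sum in the proposition is not empty. Fix a metric and a non-zero self-dual harmonic form $\omega$. Its zero set has measure zero. Fix spin$^c$ structures $\ft_1,\ft_2$ with $c_1(\ft_2)-c_1(\ft_1)=2\theta$, and spin$^c$ connections on their spinor bundles $S_i^\pm$. Let $E$ be a Hermitian bundle of rank two. We consider a unitary connection $A$ on $E$ and a pair $\Phi=(\phi_1,\phi_2)$ of sections of $S_i^+\otimes E$ satisfying
\begin{equation}\label{eq:mono}
D_A\Phi=0,\qquad F_A^+=\mu(\Phi)+ir\omega\cdot\mathrm{id}_E.
\end{equation}
Here $\mu(\Phi)\in\Lambda^+\otimes\mathfrak u(E)$ corresponds to the part of $\phi_1\phi_1^*+\phi_2\phi_2^*$ that is trace free on the spinor factor. The gauge group is the full unitary group of $E$. The circle acts by scalar multiplication on $\phi_2$.

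A configuration is \textit{split} if $A$ preserves a splitting $E=L_1\oplus L_2$ and each $\phi_i$ takes values in $S_i^+\otimes L_i$. A split solution is a pair of perturbed Seiberg-Witten solutions for $\fs_i=\ft_i\otimes L_i$. Put $K_i=c_1(\fs_i)$. We fix $c_1(E)\in H^2(Z;\Z)$ so that $K_1+K_2=c$, and sum over the finitely many choices at the end.

We have $c_1(L_1)-c_1(L_2)=L+\theta$. The off-diagonal parts of $A$, $\phi_2$ and $\phi_1$ therefore have the complex indices $a_0$, $a_1$ and $a_2$ of \eqref{eq:ind}. So the expected dimension of the moduli space is
\[
d_1+d_2+2(a_0+a_1+a_2)=2p(K_1,K_2).
\]
By the index theorem, the expected dimension for a general $E$ is $4c_2(E)$ plus a constant. Let $k$ be the value of $c_2(E)$ for which it equals $2p_0$. We consider all bundles with $c_2\le k$, and call those with $c_2<k$ the \textit{lower levels}. The hypothesis of the proposition says that $SW(\fs_1)SW(\fs_2)=0$ for every splitting in a lower level.

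Choose a large constant $\rho$. By the usual maximum principle, we may assume that for $r\ge1$ every solution of the perturbed Seiberg-Witten equations above, in any spin$^c$ structure, has $\|\phi_i\|^2<\rho r/4$. Unmarked norms are $L^2$ norms.

\begin{lemma}\label{lem:barrier}
If $\rho$ is large, and then $r$ is large, every solution of \eqref{eq:mono} with $\|\Phi\|^2\le\rho r$ has $\|\Phi\|^2<\rho r$, $\phi_1\ne0$, $\phi_2\ne0$ and trivial stabilizer. Moreover $\|F_A^+\|^2=O(r)$.
\end{lemma}

\begin{proof}
The inner product of $F_A^+$ with $i\omega\cdot\mathrm{id}$ depends only on $c_1(E)$. The Weitzenb\"ock formula therefore gives
\[
\|\nabla_A\Phi\|^2+\|F_A^+\|^2\le C(\|\Phi\|^2+r),
\]
with $C$ independent of $r$ and $c_2(E)$. This proves the last assertion.

Take any sequence of such solutions with $r\to\infty$, and put $\Psi=\Phi/\sqrt r$. By Kato's inequality $|\Psi|$ is bounded in $W^{1,2}$, and $\mu(\Psi)+i\omega\to0$ in $L^2$. After passing to a subsequence, $|\Psi|$ converges in $L^2$ and almost everywhere, and $|\mu(\Psi)+i\omega|\to0$ almost everywhere.

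At a point $x$ with $\omega(x)\ne0$, decompose spinors into the eigenspaces of $\omega$. This writes $\Psi=(\alpha,\beta)$ with $\alpha,\beta\in\operatorname{Hom}(\C^2,E_x)$. The equation $\mu(\Psi)+i\omega=0$ becomes
\[
\alpha\alpha^*-\beta\beta^*=c_0|\omega|\cdot\mathrm{id},\qquad\alpha\beta^*=0,
\]
for a universal $c_0>0$. The first equation makes $\alpha$ invertible, so $\beta=0$ and $|\Psi|^2=2c_0|\omega|$. Hence $\|\Psi\|^2\to2c_0\int|\omega|$ along the subsequence, and we take $\rho$ larger than this number. Also, at almost every point $\alpha$ is eventually invertible. Then both spinors are non-zero and the stabilizer is trivial.
\end{proof}

When $b_2^+=1$, we choose the sign of $\omega$ in \eqref{eq:mono} so that $r\to\infty$ gives our chamber. Fix $r$ so large that the lemma holds, and that the perturbation lies in our chamber for the finitely many basic pairs with sum $c$. By the bound on $F_A^+$, we may assume that it also lies in our chamber for every pair $(\fs_1,\fs_2)$ that carries a split solution.

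\subsection{Compactness and perturbations}
Fix $q>4$, and use $W^{1,q}$ configurations and $W^{2,q}$ gauge transformations. We add a variable $z\in\C$, on which all groups act trivially. For $x=(A,\Phi,z)$ put
\[
\fF(x)=\bigl(D_A\Phi,\ F_A^+-\mu(\Phi)-ir\omega,\ z^\kappa-1,\ 0\bigr)\in L^q\oplus L^q\oplus\C\oplus\C^{p_0-1}.
\]
The circle acts on $\C^{p_0-1}$ with weight one. The integer $\kappa\ge1$ will be chosen later. Modulo gauge, $\fF$ has index $2-4(k-c_2(E))$.

For a constant $C_0$, let $\cN$ be the set of gauge classes of all $x$, in all levels, with $\|\Phi\|^2\le\rho r$ and $\|\fF(x)\|_\infty\le C_0$. Let $\partial\cN$ be the subset where $\|\Phi\|^2=\rho r$, or some $\phi_i$ is zero, or the stabilizer is non-trivial. By Lemma~\ref{lem:barrier}, $\fF$ has no zero on $\partial\cN$. We write $x_n\to x$ if there are bundle isomorphisms over the complement of a finite set under which $x_n$ converges to $x$ locally uniformly.

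\begin{lemma}\label{lem:compact}
Every sequence in one level of $\cN$ has a subsequence converging in $\cN$. Either the limit lies in a strictly lower level, or the subsequence converges weakly in $W^{1,q}$ on all of $Z$. The subset $\partial\cN$ is closed.
\end{lemma}

\begin{proof}
Put $w=(1+|\Phi|^2)^{1/2}$, and pair the Weitzenb\"ock formula with $w^{2s-2}\Phi$ for $s\ge1$. The term $D_A\Phi$ is bounded, and $\langle F_A^+,\mu(\Phi)\rangle\ge-C|\Phi|^2$ pointwise. We obtain $\|\nabla w^s\|^2\le Cs^4\|w^s\|^2$. Moser iteration then bounds $\sup|\Phi|$ on $\cN$.

Hence $F_A^+$ is uniformly bounded. The Chern-Weil formula bounds $\|F_A\|$ from above and $c_2(E)$ from below. Uhlenbeck's compactness and removable singularity theorems apply to connections with bounded energy and uniformly bounded $F_A^+$ (\cite{U1}, \cite{U2}; see \cite[Section 3]{Kr} for this setting). They give weak $W^{1,q}_{\mathrm{loc}}$ convergence off a finite set, to a $W^{1,q}$ connection over $Z$. Only $F_A^-$ can concentrate, so any concentration lowers $c_2$.

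The spinors converge by the elliptic estimate, and the limit extends over the finite set because it is bounded. Finally, the stabilizer is non-trivial exactly when some parallel Hermitian endomorphism of norm one annihilates $\Phi$. This condition passes to limits, as do the other conditions defining $\partial\cN$.
\end{proof}

An \textit{admissible perturbation} $\nu$ assigns to each configuration, in each level, an element of the target of $\fF$, subject to the following conditions.
\begin{itemize}
\item It is equivariant for the gauge group and the circle, and is uniformly bounded in the sup norm.
\item It is a smooth map from $W^{1,q}$ to $W^{1,q}$.
\item It vanishes on $\partial\cN$, and $\nu(x_n)\to\nu(x)$ in $L^q$ whenever $x_n\to x$ in $\cN$.
\end{itemize}
Suppose $|\nu|\le C_0$. By a \textit{zero} of $\fF+\nu$ we always mean one with $\|\Phi\|^2\le\rho r$. The zeros form a closed subset of $\cN$ disjoint from $\partial\cN$, and $\fF+\nu$ is Fredholm with the same index as $\fF$. If all levels below a given one have no zeros, then the zero set in that level is compact in $W^{1,q}$. This follows from Lemma~\ref{lem:compact} and the elliptic estimate in Coulomb gauge.

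Suppose that a point of $\cN-\partial\cN$ is fixed by an element $\zeta\ne1$ of the circle. Then there is a parallel gauge transformation with eigenvalues $1$ and $\zeta$, so the point is split. The split points of $\cN$ involve finitely many pairs $(\fs_1,\fs_2)$. By abelian Coulomb gauge fixing, they form a set that is compact in the uniform topology.

\begin{lemma}\label{lem:approx}
Let $\cK\subset\cN$ be the set of split points, or a single orbit of the circle. Let $\xi$ be an equivariant section of the target of $\fF$ over $\cK$. Suppose that $\xi$ is continuous into $L^q$, is bounded pointwise by $C_1$, and vanishes on $\cK\cap\partial\cN$. Then $\xi$ is a limit in $L^q$, uniformly on $\cK$, of admissible perturbations bounded by $C_1+1$.
\end{lemma}

\begin{proof}
We construct a substitute for gauge fixing that is insensitive to bubbles. Put $\widehat\Phi=\Phi/(1+|\Phi|^2)^{1/2}$. Fix $x_0=(A_0,\Phi_0,z_0)\in\cK-\partial\cN$ on a bundle $E_0$. For any configuration $x$ on any $E$, let $g(x)$ be the section of $\operatorname{Hom}(E_0,E)$ that minimizes
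\[
\|\nabla g\|^2+\|g\widehat\Phi_0-\widehat\Phi\|^2,
\]
where $\nabla$ is induced by $A_0$ and $A$.

The quadratic part of this functional is at least $\varepsilon_0\|g\|^2$, with $\varepsilon_0>0$ independent of $x$. Otherwise there are $g_n$ of norm one with $\nabla g_n\to0$ and $g_n\widehat\Phi_0\to0$. The endomorphisms $g_n^*g_n$ of $E_0$ are then bounded in $W^{1,1}$. A subsequence converges in $L^1$ to a non-zero parallel endomorphism annihilating $\Phi_0$, which is impossible.

Thus $g(x)$ is the unique solution of
\[
\nabla^*\nabla g+(g\widehat\Phi_0-\widehat\Phi)\widehat\Phi_0^*=0.
\]
It is gauge equivariant, it is a smooth function of $x$ with values in $W^{2,q}$, and $g(x_0)=\mathrm{id}$. The norms $\|g\|$ and $\|\nabla g\|$ are uniformly bounded. Kato's inequality gives $d^*d|g|\le1$, so $\sup|g|$ is uniformly bounded too.

If $x_n\to x$, then any local weak limit of $g(x_n)$ is bounded, has finite energy, and solves the equation for $x$ off a finite set. Points have zero capacity, so the limit is $g(x)$. By Rellich's theorem and the sup bound, $g(x_n)\to g(x)$ in $L^q$.

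Consequently the smooth gauge invariant function
\[
\delta(x)=\|g\widehat\Phi_0-\widehat\Phi\|^2+\|g^*g-\mathrm{id}\|^2+|z-z_0|^2
\]
is continuous on $\cN$. If it vanishes, then $g$ is parallel and unitary, so $x$ is gauge equivalent to $x_0$. By compactness, the sets $\{\delta<\varepsilon\}$ for small $\varepsilon$ miss $\partial\cN$ and cut out a neighborhood basis of $x_0$ in $\cK$.

Choose a smooth approximation of $\xi(x_0)$. Transport it to every $x$ by $g(x)$, using $\psi\mapsto g\psi$ on spinors and $b\mapsto gbg^*$ on forms. The result approximates $\xi$ near $x_0$ in $\cK$. Cover the part of $\cK$ where $\xi$ is not small by finitely many such neighborhoods, and patch the sections using cutoff functions of the $\delta$'s. Then average over the circle. Finally, apply to each component a smooth radial truncation that is the identity up to radius $C_1$.
\end{proof}

\subsection{Emptying the lower levels}
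We remove the split zeros first. This is where the hypothesis of the proposition is used.

\begin{lemma}\label{lem:kill}
For suitable $\kappa$ and $C_0$, there is an admissible $\nu$ with $|\nu|\le C_0-1$ such that $\fF+\nu$ has no split zero in a lower level.
\end{lemma}

\begin{proof}
Only finitely many pairs $(\fs_1,\fs_2)$ in the lower levels carry split solutions of \eqref{eq:mono}. Consider one of them. One of its two invariants vanishes, say $SW(\fs_1)$. Let $f$ be the $U(1)$-equivariant Seiberg-Witten map of $\fs_1$ in Coulomb gauge. It has no reducible zeros, by Lemma~\ref{lem:barrier}.

We use finite dimensional reduction (cf.\ \cite{BF}). Let $U$ be a large finite dimensional spectral subspace of the target of $f$. On a large ball in a high Sobolev norm, $f^{-1}(U)$ is the graph of a small equivariant map over a finite dimensional space of forms and spinors. In that space, take the product of a ball of forms with a set of spinors obtained by removing a small ball from an invariant convex neighborhood of $0$. For suitable choices, the graph $\Omega$ over this product is a compact neighborhood of $f^{-1}(0)$ in $f^{-1}(U)$, on which $0<\|\phi_1\|^2<\rho r/2$.

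The quotient $\Omega/U(1)$ is the product of a ball and a complex projective space. The map $f$ is a section of an oriented vector bundle over it. Its relative Euler class is $SW(\fs_1)$ times a generator, and so vanishes.

When $U$ is large we are in the stable range. The only obstruction to extending $f|_{\partial\Omega}$ without zeros is then the Euler class in twisted stable cohomotopy \cite[Part II, Section 4]{CJ}. The Hurewicz map is a rational isomorphism, so this class has finite order. Taking the product with $z^\kappa-1$ on the disk $D=\{|z|\le2\}$ multiplies it by $\kappa$. Choose $\kappa$ divisible by its order, for all the pairs at once. Then there is a continuous equivariant map $\xi\colon\Omega\times D\to U\oplus\C$, zero on the boundary, such that $(f,z^\kappa-1)+\xi$ has no zero.

Let $C_1$ bound all these maps pointwise, and put $C_0=C_1+2$. Extend $\xi$ by zero to $f^{-1}(U)\times\C$. Among the configurations that occur in $\cN$ this set is closed, and its uniform and smooth topologies agree. By Tietze's theorem and averaging, $\xi$ extends to all these configurations, with values in $U\oplus\C$ and with the same bound. We can arrange that it vanishes unless $0<\|\phi_1\|^2<\rho r/2$. A zero of $(f,z^\kappa-1)+\xi$ would lie in $f^{-1}(U)\times\C$, so there is none.

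Multiply $\xi$ by a cutoff function of $\|\phi_2\|^2$ that is supported in $(0,\rho r/2)$ and equals $1$ on the Seiberg-Witten solutions for $\fs_2$. Do the same for each of our pairs, and put $\xi=0$ for all other pairs. Then $\fF+\xi$ has no split zero in a lower level. By compactness, the same holds for a close approximation $\nu$ given by Lemma~\ref{lem:approx}.
\end{proof}

\begin{lemma}\label{lem:empty}
There is an admissible $\nu$ with $|\nu|\le C_0$ such that $\fF+\nu$ has no zero in a lower level.
\end{lemma}

\begin{proof}
Start with the perturbation of Lemma~\ref{lem:kill}. Consider the lowest level containing a zero, and suppose that it has $c_2<k$. Its zero set is compact, and the circle acts freely on it. Applying Lemma~\ref{lem:approx} to orbits, we find finitely many admissible perturbations that span the cokernel at every zero. The index is negative. So by Sard's theorem, adding a small generic combination of them removes all zeros near the old zero set.

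By Lemma~\ref{lem:compact}, a sufficiently small change creates no other zeros in this level or below it, and no split zeros in any lower level. Since $\cN$ meets only finitely many levels, we finish by induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:quad}}
Take $\nu$ as in Lemma~\ref{lem:empty}. In the level $c_2=k$, the map $\fF+\nu$ is a circle equivariant Fredholm section of index two with compact zero set. Its determinant line is orientable \cite{D}.

Add a finite dimensional representation of the circle that surjects equivariantly onto the cokernels. This presents the zero set as that of an equivariant section over an oriented finite dimensional manifold. The section has a compactly supported equivariant Euler class, whose integral is zero because the index is positive. We compute this integral by the localization formula \cite{AB}.

The fixed components correspond to the pairs $(\fs_1,\fs_2)$ with $p=p_0$. The split zeros of $\fF+t\nu$ for $0\le t\le1$ form a compact set disjoint from $\partial\cN$. So the fixed part of the problem has the same virtual class as $\kappa$ copies of the product of the two Seiberg-Witten moduli spaces.

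Let $u_1,u_2$ be the usual degree two classes on the two factors, and let $\tau$ be the equivariant parameter. Since $b_1=0$, the normal operator deforms through the Coulomb slices to a constant operator twisted by the base point line bundles. Its three parts have indices $a_0,a_1,a_2$ and equivariant weights $\tau+u_1-u_2$, $\tau+u_1$ and $u_2-\tau$. The summand $\C^{p_0-1}$ contributes $\tau^{p_0-1}$. Putting $u=u_1/\tau$ and $v=-u_2/\tau$, we see that the pair contributes
\[
\pm\,\kappa\,\tau^{-1}\,\gamma(K_1,K_2)\,SW(\fs_1)\,SW(\fs_2).
\]

The orientations defined by two reductions $L_1\oplus L_2$ and $L_1'\oplus L_2'$ of $E$ differ by the parity of $(c_1(L_1)-c_1(L_1'))^2$ \cite[Section 3]{D}. The other signs depend only on the indices. Hence, after an overall sign is chosen for each $E$, the sign above depends only on the classes $K_1,K_2$ modulo torsion. Summing over the choices of $c_1(E)$ proves the proposition.\qed

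\section{Examples}\label{sec:example}
In this section, we construct our homotopy K3 surfaces and prove Theorem~\ref{thm:main}.

\subsection{Knot surgery in many directions}
Write $E(2)$ as the union of $T^3\times[0,1]$ and two copies of the complement of a fiber neighborhood in $E(1)$. Both complements are simply connected and contain a $-E_8$ plumbing. So $H_2(T^3)$ embeds as a primitive isotropic sublattice $I$ of rank three, and $I^\perp/I\cong-(E_8\oplus E_8)$.

Choose a basis of $I$ consisting of the fiber and two rim tori, in this order. For $a=1,\dots,s$, let $T_a\subset T^3\times\{a/(s+1)\}$ be a linear torus in the class $v_a=(1,a,a^2)$. Any three of the $v_a$ are independent. The tori are symplectic for a fiber sum form that is a product on the neck.

Fix $e\ge2$. For an integer vector $c=(c_{a,i})\in\Z^{s(e-1)}$, put
\[
\Delta_a(t)=1+(t^e-2+t^{-e})+\sum_{i=1}^{e-1}c_{a,i}(t^i-2+t^{-i}).
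\]
Each $\Delta_a$ is the Alexander polynomial of a fibered knot \cite{B}. Let $X_c$ be the symplectic 4-manifold obtained by knot surgery \cite{FS} on the tori $T_a$ with these knots.

Cut the neck into layers, each containing one torus. After the surgery, the fundamental group of a layer is normally generated by that of its lower boundary. Indeed, killing the latter kills the meridian of the knot, hence the knot group, hence the meridian of $T_a$. By induction, $X_c$ is simply connected. Knot surgery preserves the intersection form, so $X_c$ is homeomorphic to the K3 surface by Freedman's theorem. The knot surgery formula (\cite{FS}, \cite{F}) gives
\[
\SW_{X_c}(h)=\prod_{a=1}^s\Delta_a(e^{2v_a\cdot h}).
\]
For $s\ge3$ the basic classes span $I\otimes\R$, so Theorem~\ref{thm:planar} applies to $X_c$.

\begin{proposition}\label{prop:generic}
Given $m\geq2$ and $R$, let $s>2m$ and let $e$ be sufficiently large. Then the following holds for all $c$ outside a proper algebraic subset. If $k_1,\dots,k_m\in H_2(X_c;\R)$ are not orthogonal to $I$, then they can be rescaled so that $n\mapsto\SW_{X_c}(h+\sum n_jk_j)$ has cylinder rank greater than $R$ for almost every $h$.
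\end{proposition}

\begin{proof}
Choose $D$ with $D^m-mRD^{m-1}>3(m+1)$, and let $e>D^m$. Consider functions on the grid $\{1,\dots,D\}^m$. Those of cylinder rank at most $R$ lie in an algebraic subset $\mathcal V\subset\C^{D^m}$ of dimension at most $mRD^{m-1}$.

Allow $c$ to be complex, and put $\Pi_c(t)=\prod_a\Delta_a(t^{v_a})$ for $t\in(\C^*)^3$. For $y=(y_0,\dots,y_m)\in((\C^*)^3)^{m+1}$ and $n$ in the grid, put $t_n=y_0y_1^{n_1}\cdots y_m^{n_m}$. For each $a$, let $\mathcal Z_a$ be the constructible set of pairs $(c,y)$ satisfying the following conditions.
\begin{itemize}
\item[(i)] The numbers $t_n^{v_a}+t_n^{-v_a}$ are pairwise distinct and different from $2$.
\item[(ii)] $\Pi_c(t_n)\ne0$ for all $n$.
\item[(iii)] The function $n\mapsto\Pi_c(t_n)$ lies in $\mathcal V$.
\end{itemize}
Fix $y$ and all the polynomials except $\Delta_a$, at values that occur in $\mathcal Z_a$. By (i), (ii) and interpolation, the affine map from the coefficients of $\Delta_a$ to $(\Pi_c(t_n))_n$ is surjective. So (iii) has codimension greater than $3(m+1)$, which is the number of variables in $y$. Hence the projections of the sets $\mathcal Z_a$ to the space of coefficients lie in a proper algebraic subset. Let $c$ be an integer vector outside it.

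Each $k_j$ is orthogonal to at most two of the $v_a$. Since $s>2m$, there is an $a$ with $k_j\cdot v_a\ne0$ for all $j$. Rescale the $k_j$ to make these $m$ numbers rationally independent. Define $y$ by $y_0^v=e^{2v\cdot h}$ and $y_j^v=e^{2v\cdot k_j}$ for $v\in I$. Then (i) and (ii) hold for almost every $h$, so (iii) fails.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Theorem~\ref{thm:finite} assigns integers $(m,R)$ to each of the pairs $(X_i,W_i)$. Choose $s$ and $e$ large enough for all of them, and choose $c$ outside the finitely many algebraic subsets given by Proposition~\ref{prop:generic}.

Suppose that $X_c$ is obtained from some $X_i$ by twisting $W_i$. Then it contains blocks $N_1,\dots,N_m$ satisfying $(*)$. By Theorem~\ref{thm:planar}, there are classes $k_j$ orthogonal to $J(N_j)$ but not to $I$. After rescaling them, $(*)$ contradicts Proposition~\ref{prop:generic}.

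Finally, $X_c$ has the non-zero basic class $2e\sum_av_a$, which is divisible by $e$. Letting $e\to\infty$, we obtain infinitely many diffeomorphism types.\qed

\end{document}
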